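# Coulomb collisions in an expanding plasma: global solutions near vacuum and nonlinear stability of traveling Maxwellians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence for the three-dimensional Vlasov–Poisson–Landau system with Coulomb collisions near vacuum, for an open and dense set of directions in a weighted $C^n$ space. The data need not be analytic or close to equilibrium. The solutions obey a modified scattering law in which the field shifts trajectories logarithmically and collisions force the limiting profile to be Maxwellian on every ray. For the Landau–Coulomb equation we also prove nonlinear stability of the traveling Maxwellians $Ce^{-\alpha|v|^2-\beta|x-tv|^2}$ of arbitrary mass. The main tool is an energy weight that symmetrizes transport and collisions simultaneously and grows only linearly in the collision time.

## 1. Introduction

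We study
$$
\partial_tf+v\cdot\nabla_xf+\mu E\cdot\nabla_vf=Q(f,f),\qquad E=\nabla\phi,\quad \phi=\Delta^{-1}\rho,\quad \rho=\int f\,dv,\tag{1.1}
$$
for $x,v\in\mathbb R^3$. The constant $\mu$ may have either sign, and $\mu=0$ gives the Landau equation. The Coulomb collision operator is
$$
Q(f,h)=\operatorname{div}_v\big(A[f]\nabla_v h-b[f]h\big)=A[f]:\nabla_v^2h+8\pi fh,
$$
where $A[f]=a*_vf$, $b[f]=\operatorname{div}_vA[f]$ and $a(z)=|z|^{-1}(\mathrm{Id}-z\otimes z/|z|^2)$.

### 1.1. Previous results

In a freely expanding cloud, a collision kernel of homogeneity $\gamma$ acts at the rate $t^{-3-\gamma}$. For $\gamma>-2$ this is integrable, and collisions are a perturbation. That is the setting of the vacuum stability theorems [IS, G1, Lu, Ch] and of the stability theorems for traveling Maxwellians [BGGL, HL]. It is also the setting of Cao and Li [CaLi], who treat the relativistic Vlasov–Maxwell–Boltzmann system for $-2<\gamma\le0$.

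Charged particles have $\gamma=-3$, so their collision rate does not decay at all. The best results known in this case are the following.

* Li [Li] proved global existence and thermalization near vacuum for the Landau equation without a field, for $-3\le\gamma\le-2$. His data are real-analytic in $v$, have polynomial velocity tails, and are perturbed Gaussians in $x$. Analyticity compensates for a loss of one derivative. As he explains, his estimate does not close in finite regularity.
* Chaturvedi and Luk [CL] proved linear stability of $e^{-\alpha|v|^2-\beta|x-tv|^2}$. They showed that the macroscopic part of a perturbation need not decay, and left nonlinear stability or instability open.
* For $\mu\ne0$, global smooth solutions are known near spatially homogeneous Maxwellians [G3, DYZ, SZ]. I know of no earlier global regularity result near vacuum. For the collisionless system, see [BD, IPWW, FOPW].

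### 1.2. Results

Throughout, $N=1000$, and $C^n$ norms are supremum norms. We fix a velocity tail $\omega=e^{-\ell}$ of one of two types:

* **(G)** $\ell(v)=|v|^2$.
* **(S)** $\nabla\ell\in C_b^\infty$ and $\omega\le C\langle v\rangle^{-r}$ for some $r>3$. Examples are $\langle v\rangle^{-r}$ and $e^{-\langle v\rangle}$.

A family of Maxwellians is *nondegenerate* if its masses and temperatures are bounded above and below and its means are bounded.

Given $m>0$, put $\nu=m\omega$. We say that a global solution *thermalizes with amplitude $m$* if there is a continuous nondegenerate family of Maxwellians $(M_X)_{X\in\mathbb R^3}$ with the following property. Set $\mathcal E_\infty=\nabla_X\Delta_X^{-1}\big(\nu(X)\int M_X\big)$ and
$$
f_\infty(t,x,v)=\nu(x/t)\,M_{x/t}\big(tv-x-\mu\,\mathcal E_\infty(x/t)\log t\big).
$$
Then, for every $j$ and all $t\ge1$,
$$
\|f(t)-f_\infty(t)\|_{L^1_{x,v}}\le C_j\Big(\int\frac{\nu(X)\,dX}{(1+t\nu(X))^{j}}+m\,t^{-0.99}\Big).\tag{1.2}
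$$

**Theorem 1 (near vacuum).** Fix $\mu$, $\omega$ and $B\ge1$. There is $\varepsilon_0>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$ and $f_0=\varepsilon\,\omega(v)e^{-|x|^2}u_0(x,v)$, where $0\le u_0\in C_b^\infty$ and
$$
\|u_0\|_{C^{N+2}}\le B,\qquad \inf_v\int e^{-|x|^2}u_0(x,v)\,dx\ge 1/B.\tag{1.3}
$$
Then (1.1) has a global smooth nonnegative solution, with
$$
f\le C\varepsilon,\qquad \rho\le C\varepsilon\langle t\rangle^{-3},\qquad |E|\le C\varepsilon\langle t\rangle^{-2}.
$$
It thermalizes with amplitude $\varepsilon$. The constants depend only on $\mu,\omega,B$ and $j$. As $\varepsilon\to0$, the mass, mean and temperature of $M_X$ converge uniformly to those of $W\mapsto e^{-|W|^2}u_0(-W,X)$.

**Theorem 2 (traveling Maxwellians of any mass).** Let $\mu=0$, $\omega=e^{-|v|^2}$ and $\mathcal M_m=me^{-|v|^2-|x-tv|^2}$. For all $m,\eta>0$ there is $\delta>0$ with the following property. If $f_0=\mathcal M_m(0)\,u_0$, with $u_0\in C_b^\infty$ and $\|u_0-1\|_{C^{N+2}}\le\delta$, then the solution is global and smooth, and
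$$
\sup_{t\ge0}\|f(t)-\mathcal M_m(t)\|_{L^1\cap L^\infty}\le\eta .
$$
It thermalizes with amplitude $m$.

Uniqueness holds in the class of Proposition 3.1. The symmetry $f\mapsto c_1f(c_1t,c_1c_2x,c_2v)$ extends Theorem 2 to every $Ce^{-\alpha|v|^2-\beta|x-tv|^2}$. This answers the question left open in [CL].

Theorem 1 includes $f_0=\varepsilon\psi(x)\omega(v)$ for every nonzero $0\le\psi\in C_c^\infty$. For such data, collisions replace the profile $\psi$ by a Gaussian, however small $\varepsilon$ is.

**Scope.** Positivity of the infimum in (1.3) is an open and dense condition on $u_0\ge0$ in the $C^{N+2}$ topology. It is still a restriction. In particular, I do not treat data compactly supported in $v$. Nor do I treat a magnetic field, or the exponents $-3<\gamma\le-2$ covered in [Li].

### 1.3. Method

On the ray $x=tX$, the solution follows a homogeneous Landau flow with clock $\sigma\approx t\nu(X)$, up to a transport term with coefficient $t^{-2}$. This picture, the use of the Guillen–Silvestre theorem [GS] on each ray, and uniformly local energies also appear in [Li]. The coordinates are the pseudo-conformal ones used in [FOPW].

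Transport requires an energy that is local in velocity. Collisions require the inverse local Maxwellian $1/M$ as a weight, but transporting that weight produces an uncontrolled cubic factor. We use instead
$$
\int\frac{h^2}{p+\theta M},\qquad \theta\approx C\sigma,
$$
where $p$ is a broad Gaussian. This is a pointwise form of Caflisch's decomposition [Ca]. The growth of $\theta$ absorbs the failure of coercivity for $p$, and $p$ reduces the cubic factor to a logarithm. Derivatives may then grow like $t^{1/2+}$, which the coefficient $t^{-2}$ tolerates.

Similar growth occurs in the linear estimates of [CL]. Slowly varying Gaussian exponents are used as in [DYZ, Lu].

## 2. Tools

In this section the velocity variable is $W$. Write $\|h\|_{L^2_k}=\|\langle W\rangle^kh\|_{L^2}$ and
$$
|\zeta|_*^2=\langle W\rangle^{-3}\big(|\zeta|^2+|W\times\zeta|^2\big),\qquad
\|s\|_w^2=\int w\big(|\nabla s|_*^2+\langle W\rangle^{-1}s^2\big)\,dW .
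$$
Let $U(h)=\int(1,W,|W|^2)h\,dW$, and let $M[g]$ be the Maxwellian with moments $U(g)$. Put $L_gh=Q(g,h)+Q(h,g)$, so that $U(L_gh)=0$.

We use four known results. The constants in (T2) and (T3) are uniform over nondegenerate families, by translation and scaling.

**(T1) Oleinik's inequality** [SV, §3.2]. Let $A\ge0$ be a symmetric matrix field on a unit ball, and let $\Xi$ be a symmetric matrix. At the center, every first derivative satisfies $|\partial A:\Xi|^2\le C\|A\|_{C^2}\operatorname{tr}(\Xi A\Xi)$. In particular, $|\nabla g|^2\le C\|g\|_{C^2}\,g$ for scalar $g\ge0$.

**(T2) Linearized coercivity** [G2]. Let $\pi$ be the $L^2(M)$ projection onto $\operatorname{span}\{1,W,|W|^2\}$. Then $\int sL_M(Ms)\le-c\|s-\pi s\|_M^2$.

**(T3) Entropy production** [CDH, Theorem 1]. If $g\ge0$ has bounded entropy and fifth moment, and $M=M[g]$, then
$$
D(g):=-\int Q(g,g)\log g\ \ge\ c\int\big|\nabla\sqrt{g/M}\big|^2\langle W\rangle^{-3}M .
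$$

**(T4) The homogeneous equation.** Smooth nonnegative data bounded by a Gaussian generate a global classical solution with nonincreasing Fisher information [GS]. It is unique among bounded finite-energy solutions [Fo]. Its moments grow at most linearly in time, and its relative entropy decays faster than any power [CDH, Theorem 2 and the moment estimates]. These last bounds depend only on the initial mass, temperature, entropy and moments.

Let $\mathcal G_B$ be the set of $g\ge0$ with $\int g\ge1/B$ and $|\partial^\alpha g|\le Be^{-|W|^2/4}$ for $|\alpha|\le10$. The Maxwellians $M[g]$, $g\in\mathcal G_B$, form a nondegenerate family.

**Lemma 2.1.** Homogeneous solutions with data in $\mathcal G_B$ are bounded in $L^2_{200}$, uniformly in time, by a constant depending only on $B$.

*Proof.* By (T1), the initial Fisher information is bounded. Hence (T4) and Sobolev's inequality give a uniform $L^3$ bound. The entropy decay gives rapid decay of $g-M[g]$ in $L^1$. Interpolating this with the linear growth of higher moments bounds every moment uniformly. Finally, $\|g\|_{L^2_{200}}^4\le\int\langle W\rangle^{800}g\cdot\int g^3$. ∎

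**Lemma 2.2.**

(i) We have $A[|\psi|]\zeta\cdot\zeta\lesssim\|\psi\|_{L^2_5}|\zeta|_*^2$. If $g\ge0$, $\int g\ge1/K$ and $\|g\|_{L^2_5}\le K$, then $A[g]\zeta\cdot\zeta\ge c_K|\zeta|_*^2$.

(ii) For such $g$, and for $0<l\le l_K$,
$$
Q(g,e^{-l|W|^2})\le\big(-c_K\,l\langle W\rangle^{-1}+8\pi g\big)e^{-l|W|^2}.
$$

(iii) If $|\nabla\log w|_*\lesssim\langle W\rangle^{-1/2}$, then
$$
\Big|\int s\,Q(\psi,ws')\Big|\lesssim\|\psi\|_{L^2_5}\|s'\|_w\|s\|_w .
$$

*Proof.* (i) We have $a(W-W_*)\zeta\cdot\zeta=|(W-W_*)\times\zeta|^2/|W-W_*|^3$. If $|W|\ge\max(1,2|W_*|)$, this is $\lesssim\langle W_*\rangle^2|\zeta|_*^2$. Otherwise it is $\lesssim\langle W_*\rangle^3|W-W_*|^{-1}|\zeta|_*^2$. Cauchy–Schwarz gives the upper bound.

For the lower bound, take $|\zeta|=1$ and a fixed ball containing half the mass of $g$. Within this ball, the set where $|(W-W_*)\times\zeta|\le\delta(1+|W\times\zeta|)$ is empty or lies in a cylinder of radius $O(\delta)$. By the $L^2$ bound it carries little mass when $\delta$ is small. Integrate over the rest of the ball.

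(ii) The left side equals $(4l^2A[g]W\cdot W-2l\operatorname{tr}A[g]+8\pi g)e^{-l|W|^2}$. By (i), $A[g]W\cdot W\lesssim\langle W\rangle^{-1}\lesssim\operatorname{tr}A[g]$.

(iii) The integral equals
$$
-\int w\nabla s\cdot\big(A[\psi]\nabla s'+s'A[\psi]\nabla\log w-s'b[\psi]\big).
$$
Part (i) bounds the first two terms. The same splitting as in (i) gives
$$
|b[\psi]|\lesssim\langle W\rangle^{-2}\|\psi\|_{L^1}+\langle W\rangle^{-3}J,\qquad J=|\cdot|^{-2}*(\langle\cdot\rangle^3|\psi|).
$$
The Hardy–Littlewood–Sobolev inequality gives $\|J\|_{L^6}\lesssim\|\psi\|_{L^2_5}$. Sobolev's inequality gives $\|\langle W\rangle^{-3/2}\sqrt w\,s'\|_{L^3}\lesssim\|s'\|_w$. Hence $\int w\langle W\rangle^3|b[\psi]|^2s'^2\lesssim\|\psi\|_{L^2_5}^2\|s'\|_w^2$, which bounds the last term. ∎

## 3. Bounded time intervals

Put $y=x-tv$, $k(t)=\frac{2+t}{2+2t}$ and $Z=\omega(v)e^{-k(t)|y|^2}$. In case (G), set $r=10$. Define
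$$
[F]_n=\|F/Z\|_{C^n(\mathbb R^6)},\qquad \{F\}_n=\max_{|\alpha|\le n}\sup\langle v\rangle^r\langle y\rangle^{r+4}|\partial^\alpha F| .
$$
Constants in this section may depend on the length of the time interval. We have $\{F\}_n\lesssim[F]_n$. For $|\alpha|\le n$, the density and field of $F$ satisfy $\langle x\rangle^r|\partial^\alpha\rho|+\langle x\rangle^2|\partial^\alpha E|\lesssim\{F\}_n$.

**Proposition 3.1.** Let $f_0\ge0$ have all $[f_0]_n$ finite.

(a) There is a unique maximal nonnegative solution with all $[f]_n$ locally bounded in time. If its lifespan is finite, then $\{f\}_2$ is unbounded.

(b) Fix $t_0$. For the data of Theorem 1 and small $\varepsilon$, the solution exists on $[0,t_0]$, and $[f-f_0(x-tv,v)]_N\lesssim\varepsilon^2$ there.

(c) Fix $t_0$. For the data of Theorem 2 and small $\delta$, the solution exists on $[0,t_0]$, and $\sup_{[0,t_0]}[f-\mathcal M_m]_N\to0$ as $\delta\to0$.

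*Proof.* Given $F\ge0$, with field $E=\nabla\phi$, consider the linear equation
$$
\partial_th+v\cdot\nabla_xh+\mu E\cdot\nabla_vh=Q(F,h).\tag{3.1}
$$
In case (S), write $h=Zu$. In case (G), write $h=e^{2\mu\phi}Zu$, which cancels the unbounded term $2\mu E\cdot v$. In that case we assume that $F$ satisfies the continuity equation, as solutions of (3.1) do. Then $\partial_t\phi=-\Delta^{-1}\operatorname{div}\int vF\,dv$, so
$$
\|\partial_t\phi\|_{C^n}\lesssim\{F\}_n.\tag{3.2}
$$
The equation for $u$ has the following form, with $S=0$:
$$
\partial_tu+v\cdot\nabla_xu+|k'||y|^2u=A[F]:\nabla_v^2u+b_1\cdot\nabla_vu+(c_0+c_1\cdot y)u+\langle y\rangle S .\tag{3.3}
$$
The coefficients $\mathfrak a=(A[F],b_1,c_0,c_1)$ are linear in $F$, and $\|\mathfrak a\|_{C^n}\lesssim\{F\}_n$.

To see this, note that the unbounded part $z$ of $\nabla_v\log Z$ is $2kty$ in case (S) and $2kty-2v$ in case (G). In both cases $a(v-v_*)(z-z_*)=0$. Hence $A[F]z=\int a(v-v_*)z_*F_*\,dv_*$ and $A[F]z\cdot z=\int a(v-v_*)z_*\cdot z_*F_*\,dv_*$. These expressions and their derivatives are bounded.

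Apply the maximum principle to $\sum_{|\alpha|\le n}|\partial^\alpha u|^2$. Terms with exactly one derivative on $A[F]$ are absorbed by the diffusion, using (T1). Terms growing like $\langle y\rangle$ are absorbed by $|k'||y|^2$. Interpolating the remaining products gives, for $n\ge2$,
$$
\begin{aligned}
\|u(t)\|_{C^n}^2\lesssim\|u(0)\|_{C^n}^2+\int_0^t\Big(&(1+\|\mathfrak a\|_{C^2}^2)\|u\|_{C^n}^2\\
&+\|\mathfrak a\|_{C^n}^2\|u\|_{C^2}^2+\|S\|_{C^n}^2\Big)dt'.
\end{aligned}\tag{3.4}
$$
For $n=0$ the same estimate holds without the term $\|\mathfrak a\|_{C^n}^2\|u\|_{C^2}^2$. These bounds also allow us to solve (3.1) by vanishing viscosity, preserving nonnegativity.

Iterate (3.1), starting from the free solution. By (3.2) and (3.4), the iterates are bounded in $[\,\cdot\,]_2$ for a time depending on $[f_0]_2$. They are then bounded in every $[\,\cdot\,]_n$ on the same interval, because the estimates are linear in the highest norm. Differences solve (3.3) with $\|S\|_{C^0}\lesssim[F-\tilde F]_0\|u\|_{C^2}$. This gives convergence, uniqueness and Lipschitz dependence in $[\,\cdot\,]_0$. If $\{f\}_2$ is bounded, (3.2) and (3.4) bound $[f]_2$. This proves (a).

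For (b), the same estimates give $[f]_{N+2}\lesssim\varepsilon$. The difference between $u$ and its free counterpart then solves (3.3) with data and source $O(\varepsilon^2)$ in $C^N$.

For (c), $[f]_{N+2}$ stays bounded as long as $[f-\mathcal M_m]_2\le1$. Interpolating with $[f-\mathcal M_m]_0\lesssim\delta$ closes a continuity argument and gives the claim. ∎

## 4. The late-time problem

Fix $m>0$ and a large time $t_0$. For $t\ge t_0$ put
$$
X=x/t,\qquad V=tv-x,\qquad \nu=m\omega(X),\qquad\sigma=\nu\,(t-t_0).
$$
Let $\varrho(t,X)=t^3\rho(t,tX)$ and $\mathcal E=\nabla\Delta^{-1}\varrho=t^2E(t,tX)$. Define
$$
\Phi(t,X)=\mu\int_{t_0}^t\mathcal E(t',X)\frac{dt'}{t'},\qquad W=V-\Phi,\qquad G(t,X,W)=f(t,x,v).
$$
This change of variables preserves volume. The Coulomb operator commutes with translations and dilations of velocity, so (1.1) becomes
$$
\partial_tG+t^{-2}\mathcal TG=Q(G,G),\qquad \mathcal T=V\cdot\nabla_X-(V\cdot\nabla_X\Phi)\cdot\nabla_W .
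$$
Here $V=W+\Phi$, $Q$ acts in $W$, and the vector field $\mathcal T$ is divergence free.

We normalize by writing $G=\Omega g$, with $\Omega=\nu e^{\xi\cdot W}$. The vector $\xi(t,X)$ and an inner region $I$ of $(t,X)$-space are defined as follows.

* In case (S), $\xi=0$ and $I$ is everything.
* In case (G), $\xi=-2\chi X/t$ and $I=\{|X|^2<10\log t\}$. Here $\chi=\chi_0(|X|^2/\log t)$, where $\chi_0$ is a smooth cutoff equal to $0$ on $[0,10]$ and to $1$ on $[11,\infty)$.

Let $O$ be the complement of $I$. Then
$$
\partial_tg+t^{-2}(\mathcal T+\mathfrak c)g=\mathcal C,\qquad \mathcal C=A[G]:(\nabla_W+\xi)^{\otimes2}g+8\pi Gg.\tag{4.1}
$$
In $I$ we have $\mathcal C=\nu Q(g,g)$. The coefficient $\mathfrak c$ is $-V\cdot\nabla\ell(X)$ in case (S). In case (G) it is
$$
\mathfrak c=-2(1-\chi+t\partial_t\chi)X\cdot W-2X\cdot\Phi+\mathcal T(\xi\cdot W).\tag{4.2}
$$
The purpose of $\xi$ is to remove the unbounded term $X\cdot W$ at large $X$. Indeed, in case (G),
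$$
m\omega(v)/\Omega=\exp\big(-2(1-\chi)X\cdot W/t-2X\cdot\Phi/t-|V|^2/t^2\big).\tag{4.3}
$$

From now on, $\partial^\alpha$ denotes derivatives in $(X,W)$. By Proposition 3.1, (4.1) and (4.3), all $\partial^\alpha g$ and $\partial_t\partial^\alpha g$ are $O(e^{-|W|^2/4})$, uniformly in $X$, on compact intervals of existence. This justifies the integrations by parts below and makes the bootstrap norms continuous in time.

Write $M=M[g(t,X,\cdot)]$ and $R=g-M$.

**Theorem 3.** Fix $\mu,\omega,B$, and let $t_0$ be sufficiently large. Let $0<m\le B$. Suppose that a solution from Proposition 3.1 exists at time $t_0$ and satisfies
$$
|\partial^\alpha g(t_0)|\le Be^{-|W|^2/4}\quad(|\alpha|\le N),\qquad \inf_X\int g(t_0)\,dW\ge1/B.\tag{4.4}
$$
Then it is global. Moreover, for some $\Lambda>0$, all $t\ge t_0$, all $X$ and all $j$,
$$
g\lesssim e^{-\Lambda|W|^2},\qquad\|g\|_{H^{10}_W}\lesssim1,\qquad|\partial_tU(g)|\lesssim t^{-1.993},\tag{4.5}
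$$
$$
\|R\|_{L^2_W}\lesssim_j(1+\sigma)^{-j}+\big((1+\sigma)t\big)^{-0.99},\tag{4.6}
$$
$$
\|R(t)\|_{L^2_W}\lesssim\big(\|R(t_0)\|_{L^2_W}+t_0^{-0.99}\big)^{1/4}.\tag{4.7}
$$
The constants are independent of $t_0$ and $m$.

This theorem assumes neither small mass nor closeness to equilibrium. Sections 5–7 prove it.

## 5. The bootstrap and relaxation on each ray

Fix a compact neighborhood $\mathcal K$ of the Maxwellian parameters of $\mathcal G_B$, with positive masses and temperatures. Let $K_0\ge B$ bound the $L^2_{200}$ norms of the solutions in Lemma 2.1 and of the Maxwellians with parameters in $\mathcal K$. Put $K=2K_0+2$.

Choose $\Lambda\le\min(1/16,l_K/2)$ so small that these Maxwellians are $O(e^{-2\Lambda|W|^2})$. Set
$$
\lambda=\Lambda/1000,\qquad q(t)=1+t^{-1/8},\qquad\tau=0.51/N .
$$
Implicit constants depend only on $\mu,\omega,B$, and never on $t_0$. We take $t_0$ large last.

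Assume that, on an interval $[t_0,t_1]$,
$$
\sup_X\|g\|_{L^2_{200}}\le K,\tag{B1}
$$
$$
\max_{|\alpha|\le N}\ \sup_{X_0}\big\|e^{\lambda|W|^2/2}\partial^\alpha g\big\|_{L^2(B_1(X_0)\times\mathbb R^3)}\le t^{0.51}.\tag{B2}
$$
Both hold strictly at $t_0$. We will improve each by a factor of $2$.

### 5.1. Source terms

On unit balls of $\mathbb R^6$ we have
$$
\|\nabla^jh\|_{L^\infty}\lesssim\|h\|_{L^2}^{1-(j+3)/n}\|h\|_{H^n}^{(j+3)/n}\qquad(j+3<n).\tag{5.1}
$$
With $\lambda_1=\lambda/N$, this gives
$$
|\partial^\alpha g|\lesssim t^{\tau(|\alpha|+3)}e^{-\lambda_1|W|^2}\qquad(|\alpha|\le N-4).\tag{5.2}
$$
Let $\tilde\nu=\nu$ in case (S) and $\tilde\nu=me^{-|X|^2/2}$ in case (G). Since $|\xi|\le2|X|/t_0$,
$$
|\partial^\alpha\Omega|\lesssim\tilde\nu\,e^{\lambda_1|W|^2/2}.\tag{5.3}
$$

*Outer coefficients.* For $X$ within distance $1$ of $O$, we have $\tilde\nu\langle X\rangle^j\lesssim_j t^{-4}$. There the coefficients $A[G]$, $A[G]\xi$, $A[G]\xi\cdot\xi$ and $G$ of $\mathcal C$ are $O(t^{-3})$, together with $N-4$ derivatives. Their derivatives up to order $N$ are $O(t^{-3})$ in $L^2_X(L^\infty_W+L^2_W)$ on unit balls in $X$. Also $\sigma\le1/4$ in $O$.

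*Transport coefficients.* Recall that $\varrho=\int\Omega g\,dW$ and $\tilde\nu\lesssim\langle X\rangle^{-r}$. The Newtonian kernel and the interior $L^2$ elliptic estimate give
$$
\langle X\rangle|\nabla^j\Phi|\lesssim t^{\tau(j+3)}\quad(j\le N-4),\qquad
\|\langle X\rangle\nabla^j\Phi\|_{L^2(B_1(X_0))}\lesssim t^{0.51}\quad(j\le N+1).
$$
The coefficients of $\mathcal T$ are polynomials in $W$ of degree at most one, and $\mathfrak c$ is one of degree at most two. Let $\mathfrak b(t,X)$ be any coefficient of these polynomials. By (4.2), it is a sum of products of at most two factors $\langle X\rangle\Phi$, $\langle X\rangle\nabla\Phi$ (at most one of the second kind) with a function whose derivatives of all orders are $O(\log t)$. Hence
$$
|\nabla^j\mathfrak b|\lesssim t^{\tau(j+8)}\quad(j\le N-5),\qquad\|\nabla^j\mathfrak b\|_{L^2(B_1(X_0))}\lesssim t^{0.52}\quad(j\le N).\tag{5.4}
$$
Here and below, at most one factor in a product has too many derivatives for a pointwise bound. We estimate that factor in $L^2$.

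Put $h_\alpha=\partial^\alpha g$ and $U_\alpha=U(h_\alpha)$. Then
$$
\partial_th_\alpha=\mathbf 1_I\,\partial^\alpha\big(\nu Q(g,g)\big)+S_\alpha,\qquad S_\alpha=-t^{-2}\partial^\alpha(\mathcal T+\mathfrak c)g+\mathbf 1_O\,\partial^\alpha\mathcal C.\tag{5.5}
$$

**Lemma 5.1.** We have
$$
|S_\alpha|\lesssim t^{-4/3}e^{-c|W|^2}\quad(|\alpha|\le N-6),\qquad|S_0|\lesssim t^{-1.993}e^{-c|W|^2},\tag{5.6}
$$
$$
|S_0|\lesssim t^{-1.993}\sqrt g\,e^{-c|W|^2}\quad\text{in }I,\tag{5.7}
$$
$$
|U_\alpha|\lesssim1\quad(|\alpha|\le N-6),\qquad\|U_\alpha\|_{L^2(B_1(X_0))}\lesssim1\quad(|\alpha|\le N-1).\tag{5.8}
$$
Moreover $|\partial_tU_0|\lesssim t^{-1.993}$, $\int g\ge1/(2B)$, and the parameters of $M$ stay in $\mathcal K$.

*Proof.* By (5.2) and (5.4), the transport part of $S_\alpha$ is $O(t^{-2+\tau(|\alpha|+12)}e^{-c|W|^2})$. The outer part is $O(t^{-2}e^{-c|W|^2})$. This gives (5.6). Bounding $\nabla g$ by (T1) gives (5.7).

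The collision term in $I$ has zero moments, so $\partial_tU_\alpha=U(S_\alpha)$. For $|\alpha|\le N-1$, the transport part has at most $N$ derivatives on $g$. So does the outer part, after one integration by parts in $W$. Thus (B2), (5.2) and (5.4) give $\|U(S_\alpha)\|_{L^2(B_1(X_0))}\lesssim t^{-4/3}$. The remaining claims follow by integrating in time and taking $t_0$ large. ∎

### 5.2. Velocity regularity and tails

**Lemma 5.2.** We have $\|g\|_{H^{10}_W}\lesssim1$ and $g\lesssim e^{-\Lambda|W|^2}$.

*Proof.* Fix $X$ and let $Y=1+\|\langle W\rangle^{-3/2}g\|_{H^{11}_W}$. Interpolation with (B1) gives
$$
\|\langle W\rangle^2g\|_{H^s}\lesssim Y^{s/11}\qquad(0\le s\le 43/4).
$$
Also $\|\nabla a*\psi\|_{L^\infty}\lesssim\|\psi\|_{L^2\cap L^4}\lesssim\|\psi\|_{H^{3/4}}$. For a $W$-derivative of order at most $10$, write $\partial^\alpha Q(g,g)=\operatorname{div}(A[g]\nabla h_\alpha+J_\alpha)$. Then
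$$
\begin{aligned}
\|\langle W\rangle^{3/2}J_\alpha\|_{L^2}&\lesssim\sum_{j=1}^{10}\|g\|_{H^{j-1/4}}\|\langle W\rangle^2g\|_{H^{11-j}}+\sum_{j=0}^{10}\|g\|_{H^{j+3/4}}\|\langle W\rangle^2g\|_{H^{10-j}}\\
&\lesssim Y^{43/44}.
\end{aligned}
$$
By Lemma 2.2(i),
$$
2\langle Q(g,g),g\rangle_{H^{10}}\le-cY^2+CY^{2-1/44}\le C-\|g\|_{H^{10}}^2 .
$$
The source in (5.5) is integrable in time with values in $H^{10}_W$. This proves the first bound. Interpolation with (B1) then gives $g\lesssim\langle W\rangle^{-10}$.

For the second bound, regard (4.1) as a linear equation for $g$, with $G$ and $\Phi$ given. Consider
$$
\bar g=C_0\langle X\rangle^\delta e^{-\Lambda q(t)\langle W\rangle^2},\qquad 0<\delta\le1.
$$
Its time derivative is $\frac\Lambda8t^{-9/8}\langle W\rangle^2\bar g$. The transport terms, and the collision term in $O$, are $O(t^{-4/3}\langle W\rangle^2\bar g)$. By Lemma 2.2(ii), $Q(g,\bar g)\le0$ for $|W|\ge R_0$, where $R_0$ is a constant. So $\bar g$ is a strict supersolution outside $I\times\{|W|\le R_0\}$.

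Choose $C_0$, independently of $\delta$, so that $g<\bar g$ on that set and at $t=t_0$. Since $g/\bar g\to0$ at infinity, a first contact point would contradict the maximum principle. Let $\delta\to0$. ∎

This proves (4.5). Using the Gaussian bound in (5.1) also improves the tails of lower derivatives:
$$
\begin{aligned}
|h_\alpha|&\lesssim t^{\tau(|\alpha|+3)}e^{-\Lambda|W|^2/3}&&(|\alpha|\le600),\\
|S_\alpha|&\lesssim t^{-4/3}e^{-\Lambda|W|^2/4}&&(|\alpha|\le501).
\end{aligned}\tag{5.9}
$$

### 5.3. Relaxation

**Lemma 5.3.** Estimates (4.6) and (4.7) hold. Furthermore,
$$
|R|+|\nabla_WR|\lesssim(1+\sigma)^{-5/4}e^{-\Lambda|W|^2/20}.\tag{5.10}
$$

*Proof.* Fix $X$ and let $H=\int g\log(g/M)$. Since $g$ is bounded and $\log_+(g/M)\lesssim\langle W\rangle^2$,
$$
\|R\|_{L^2}^2\lesssim\int(\sqrt g-\sqrt M)^2\le H\lesssim\int\langle W\rangle^2(\sqrt g-\sqrt M)^2\lesssim\|R\|_{L^2}^{1/2}.\tag{5.11}
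$$
The measure $\langle W\rangle^{-3}M$ is a bounded perturbation of a uniformly log-concave measure, so it satisfies a Poincaré inequality. By (T3), there is a bounded number $z\ge0$ with
$$
\int\langle W\rangle^{-3}(\sqrt g-z\sqrt M)^2\lesssim D(g).
$$
Hölder's inequality and the Gaussian tails give $\int\langle W\rangle^2(\sqrt g-z\sqrt M)^2\lesssim_\delta D(g)^{1/(1+\delta)}$ for every $\delta>0$. Equality of the masses gives $|1-z|\lesssim\|\sqrt g-z\sqrt M\|_{L^2}$. Therefore $D(g)\gtrsim_\delta H^{1+\delta}$.

Because $g$ and $M$ have the same moments, in $I$ we have
$$
\partial_tH=-\nu D(g)+\int S_0\log(g/M).
$$
If $g$ has zeros, this identity follows by replacing $\log g$ with $\log(g+\epsilon)$. The limit $\epsilon\to0$ is dominated, by (T1) and (5.7).

Now use the elementary inequality $\sqrt g\,|\log(g/M)|\le2|\sqrt g-\sqrt M|\big(1+\log_+(g/M)\big)$. Together with (5.7), it gives
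$$
\partial_tH\le-c_\delta\nu H^{1+\delta}+Ct^{-1.993}H^{1/2}\qquad\text{in }I.\tag{5.12}
$$
Before the ray enters $I$, $g$ changes by $O(t_0^{-0.99})$, by (5.6). So (5.11) and (5.12) give (4.7).

Estimate (4.6) is trivial for $\sigma\le1$. For $\sigma\ge1$, divide (5.12) by $\nu\ge\sigma/t$ and work on the clock interval $[\sigma/2,\sigma]$. On it, $t$ varies by at most a factor of two. Let $\zeta=\sigma^{-1}t^{-0.993}$, evaluated at the right endpoint. Whenever $H^{1/2+\delta}\ge C_\delta\zeta$, we have $\partial_\sigma H\le-\frac12c_\delta H^{1+\delta}$. Hence
$$
H\lesssim_\delta\sigma^{-1/\delta}+\zeta^{2/(1+2\delta)}.
$$
Taking $\delta$ small proves (4.6).

Since $1+\sigma\lesssim t$, it follows that $\|R\|_{L^2}\lesssim(1+\sigma)^{-1.98}$. Local interpolation with the $H^{10}_W$ bound shows that $|R|+|\nabla_WR|$ is both $O((1+\sigma)^{-1.48})$ and $O(e^{-\Lambda|W|^2/2})$. Their geometric mean, with weights $9/10$ and $1/10$, gives (5.10). ∎

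**Lemma 5.4.** For large $t_0$, (B1) holds with $K/2$ in place of $K$.

*Proof.* By (5.10), $\|g\|_{L^2_{200}}\le K_0+1$ once $\sigma\ge\sigma_1$, where $\sigma_1$ is independent of $t_0$.

Suppose that this bound fails at some $\sigma\le\sigma_1$, for a sequence of solutions and rays with $t_0\to\infty$. Parametrize each ray by $s=\int_{t_0}^t\nu\mathbf 1_I\,dt'\le\sigma_1$. By (5.5) and (5.6),
$$
g(s)=g|_{t=t_0}+\int_0^sQ(g,g)\,ds'+o(1)\quad\text{in }L^2_W.
$$
By Lemma 5.2 and the Arzelà–Ascoli theorem, a subsequence converges in $L^2_{200}\cap H^9$, uniformly up to the times of failure. The limit is a bounded classical solution of the homogeneous equation with datum in $\mathcal G_B$. By uniqueness and Lemma 2.1, its $L^2_{200}$ norm is at most $K_0$. This is a contradiction. ∎

## 6. The energy weight

Let $p=e^{-\lambda q(t)|W|^2}$. Then $M\lesssim p$, and (5.10) gives
$$
\|g/p\|_p\lesssim1,\qquad\|R\|_{L^2_5}+\|R/p\|_p\lesssim(1+\sigma)^{-5/4}.\tag{6.1}
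$$

**Lemma 6.1 (coercivity).** There are constants $c,C_1,\sigma_0>0$ with the following property. Put
$$
\theta=C_1(\sigma-\sigma_0)_+,\qquad w=p+\theta M,\qquad d(s)=\|s\|_p^2+\theta\|s-\pi s\|_M^2 .
$$
Then, for all $s$,
$$
2\int sL_g(ws)+c\,d(s)\le C_1\int Ms^2.\tag{6.2}
$$

*Proof.* The form $\int sL_g(ws)$ is linear in $w$, so we can treat $p$ and $M$ separately. Integration by parts gives
$$
\int sQ(g,ps)=-\int pA[g]\nabla s\cdot\nabla s+\frac12\int s^2Q(g,p).
$$
By Lemma 2.2(iii) and (6.1), $|\int sQ(ps,g)|\lesssim\|ps\|_{L^2_5}\|s\|_p$. Parts (i) and (ii) of that lemma now yield
$$
2\int sL_g(ps)\le-3c\|s\|_p^2+C\int\langle W\rangle^{-10}ps^2\le-2c\|s\|_p^2+C_1\int Ms^2 .
$$
In the last step we absorbed the region of large $W$, and used the lower bound for $M$ on a fixed ball. This fixes $C_1$.

Next, $L_g=L_M+L_R$ and $\|Ms/p\|_p+\|Ms\|_{L^2_5}\lesssim\|s\|_p$. By (T2), Lemma 2.2(iii) with weight $p$, and (6.1),
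$$
2\int sL_g(Ms)\le-c\|s-\pi s\|_M^2+C(1+\sigma)^{-5/4}\|s\|_p^2 .
$$
Multiply by $\theta$ and add. Since $\theta(1+\sigma)^{-5/4}\le C_1\sigma_0^{-1/4}$, a large $\sigma_0$ gives (6.2). ∎

Choose $C_2$ with $C_1M\le C_2p$, and set
$$
\Gamma=e^{C_2\min(\sigma,\sigma_0)},\qquad\mathfrak w=\Gamma w .
$$
Then $\Gamma\approx1$ and $1+\theta\approx1+\sigma$. If we differentiate only the explicit dependence on $\sigma$, we have $\Gamma^{-1}\partial_\sigma\mathfrak w\ge C_1M$ almost everywhere. This will cancel the right side of (6.2).

**Lemma 6.2.** For both $\mathcal D=\partial_t$ and $\mathcal D=\partial_t+t^{-2}\mathcal T$,
$$
\Gamma^{-1}\mathcal D\mathfrak w\ge C_1\nu M+c\,t^{-9/8}\langle W\rangle^2w-Ct^{-9/8}(\log t)\,w.\tag{6.3}
$$

*Proof.* The first term comes from $\partial_t\sigma=\nu$. Since $\theta\lesssim t$ and $M/p$ has Gaussian decay, splitting at $|W|^2=C\log t$ gives
$$
\theta\langle W\rangle^jM\lesssim(\log t)^{j/2}w\qquad(j=2,3).\tag{6.4}
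$$
Thus $\partial_tp=\frac\lambda8t^{-9/8}|W|^2p$ is bounded below by the last two terms of (6.3).

It remains to absorb the other terms. We have $|\mathcal Tp|\lesssim t^{0.01}\langle W\rangle^2p$. By Lemma 5.1, $|\mathcal DM|\lesssim t^{-4/3}\langle W\rangle^3M$, and (6.4) applies. Finally, $\sigma|\nabla\ell|\,|\partial_\sigma\mathfrak w|\lesssim(\log t)w$, so $t^{-2}|\mathcal T\sigma|\,|\partial_\sigma\mathfrak w|\lesssim t^{-4/3}\langle W\rangle w$. All of these are absorbed when $t_0$ is large. ∎

For a function $h$, put $s=h/w$, $e(h)=\int h^2/\mathfrak w\,dW$ and $n(h)=\|s\|_w^2$. The vector $\nabla_W\log w$ is a convex combination of $\nabla_W\log p$ and $\nabla_W\log M$. Hence Lemma 2.2(iii) applies to $w$, uniformly in $\theta$. Directly from the definitions,
$$
n(h)\lesssim e(h)+e(\nabla_Wh),\qquad\|h\|_{L^2_5}^2\lesssim(1+\sigma)\min\{e(h),n(h)\}.\tag{6.5}
$$
Let $|\pi s|$ denote the size of the five coefficients of $\pi s$. Then $|\pi s|\lesssim|U(Ms)|\lesssim\|s\|_p$. Since $\theta U(Ms)=U(h)-U(ps)$, we also have $(1+\theta)|\pi s|\lesssim|U(h)|+\|s\|_p$. Consequently
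$$
\|s-\pi s\|_w^2\lesssim d(s),\qquad n(h)\lesssim d(s)+\frac{|U(h)|^2}{1+\sigma}.\tag{6.6}
$$

Write $s_\alpha,e_\alpha,n_\alpha,d_\alpha$ for these quantities when $h=h_\alpha$. From $w\gtrsim(1+\sigma)M$ and (5.8), we get
$$
e(\partial^\alpha M)\lesssim(1+\sigma)^{-1}\qquad(|\alpha|\le N-6).\tag{6.7}
$$
Together with (5.10), this gives $e_0+n_0\lesssim(1+\sigma)^{-1}$.

## 7. Derivative estimates

For $1\le|\alpha|\le N$, Leibniz's rule in $I$ gives
$$
\partial^\alpha\big(\nu Q(g,g)\big)=\nu L_gh_\alpha+\nu F_\alpha,\qquad F_\alpha=\sum\nolimits'c_{\beta\beta'}(X)\,L_{h_\beta}h_{\beta'} .
$$
The sum $\sum'$ runs over $|\beta|,|\beta'|<|\alpha|$ with $|\beta|+|\beta'|\le|\alpha|$. The coefficients come from derivatives of $\nu$ and are $O((\log t)^{N/2})$ in $I$.

Since $U(F_\alpha)=0$, we may test $F_\alpha$ with $s_\alpha-\pi s_\alpha$ in place of $s_\alpha$. Lemma 2.2(iii), (6.6), (6.2) and Young's inequality then give, in $I$,
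$$
\begin{aligned}
2\int s_\alpha\,\partial^\alpha\big(\nu Q(g,g)\big)&-C_1\nu\int Ms_\alpha^2\\
&\le-c\nu d_\alpha+C\nu(\log t)^N\sum\nolimits'\|h_\beta\|_{L^2_5}^2\,n_{\beta'} .
\end{aligned}\tag{7.1}
$$
We use this inequality twice: first on a single ray, then integrated in $X$. Fix $\kappa=10^{-6}$.

**Lemma 7.1.** In $I$, we have $n_\alpha\lesssim t^\kappa/(1+\sigma)$ for $|\alpha|\le500$.

*Proof.* **Short clock times.** Fix $X$. For $j\le501$, let
$$
y_j(t)=1+\sum_{1\le|\alpha|\le j}\Big(\sup_{[t_0,t]}e_\alpha+\int_{t_0}^t\nu\mathbf 1_I\,d_\alpha\,dt'\Big).
$$
Use (5.5), (5.9), (7.1), and (6.3) with $\mathcal D=\partial_t$. By (5.8), (6.5) and (6.6), for $1\le|\alpha|\le j$,
$$
\partial_te_\alpha+c\nu\mathbf 1_Id_\alpha\lesssim t^{-9/8}(\log t)(1+e_\alpha)+\nu\mathbf 1_I(\log t)^N(1+\sigma)\,y_{j-1}\Big(1+\sum_{1\le|\beta|<j}d_\beta\Big).
$$
Gronwall's inequality gives $y_j\lesssim(\log t)^N(1+\sigma)^2y_{j-1}^2$. Since $y_0=1$, we obtain $y_{501}\lesssim((1+\sigma)\log t)^{P}$ for an absolute constant $P$. By (6.5), this proves the lemma when $\sigma\le t^{\kappa_1}$, where $\kappa_1=\kappa/(2P+2)$.

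**Long clock times.** Suppose $\sigma\ge t^{\kappa_1}$. On the ball of radius $1/\log t$ around $X$, the clock $\sigma$ changes by a bounded factor. So (4.6), with $j$ large, gives $\|R\|_{L^2_W}\lesssim(\sigma t)^{-0.99}$ there. By (5.2) and (5.8), all derivatives of $R$ of order at most $994$ are $O(t^{0.51})$.

Apply (5.1) with $n=994$, rescaled to balls of radius $1/\log t$. Since $504/994<0.51$ and $\sigma\lesssim t$, for $|\alpha|\le501$ we get
$$
|\partial^\alpha R|\lesssim(\log t)^C(\sigma t)^{-0.99\cdot0.49}\,t^{0.51\cdot0.51}\lesssim\sigma^{-1/2}t^{-0.2}.
$$
By (5.8) and (5.9), also $|\partial^\alpha R|\lesssim\sigma^{-1/2}t^{1.01}e^{-\Lambda|W|^2/3}$. The geometric mean with weights $9/10$ and $1/10$ gives
$$
|\partial^\alpha R|\lesssim\sigma^{-1/2}e^{-\Lambda|W|^2/30}.
$$
Hence $e(\partial^\alpha R)\lesssim1/\sigma$. Now (6.5) and (6.7) finish the proof. ∎

**Lemma 7.2.** The left side of (B2) is $O(t^{0.502})$.

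*Proof.* Fix $X_0$ and let $\varpi=e^{-\langle X-X_0\rangle}$. Define
$$
\mathfrak E=\sum_{1\le|\alpha|\le N}t^{-3\kappa|\alpha|}\int\varpi\,e_\alpha\,dX,\qquad\mathfrak G_\alpha=\iint\varpi\langle W\rangle^2\frac{h_\alpha^2}{\mathfrak w}\,dW\,dX .
$$
This time we keep the transport on the left:
$$
(\partial_t+t^{-2}\mathcal T)h_\alpha=\partial^\alpha\mathcal C-t^{-2}\big([\partial^\alpha,\mathcal T]g+\partial^\alpha(\mathfrak cg)\big).
$$
Multiply by $2\varpi h_\alpha/\mathfrak w$ and integrate. There are four groups of terms.

*Transport.* Since $\mathcal T$ is divergence free, it falls only on $\varpi/\mathfrak w$, and no derivative is lost. By (6.3), the weight supplies the term $-C_1\nu\int Ms_\alpha^2$ needed in (7.1). Its remaining contribution is at most
$$
-ct^{-9/8}\mathfrak G_\alpha+Ct^{-9/8}\log t\int\varpi e_\alpha\,dX.\tag{7.2}
$$
The derivative of $\varpi$ contributes $O(t^{-4/3}\mathfrak G_\alpha)$.

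*Commutators.* Each term is bounded by $t^{-2}\langle W\rangle^2|\nabla^j\mathfrak b|\,|h_\beta|$, where $j,|\beta|\le|\alpha|$ and $j+|\beta|\le N+1$. If $j\le N-5$ and $\beta\ne0$, use the pointwise bound in (5.4). Otherwise $|\beta|\le5$, and we use (5.9) with the $L^2$ bound in (5.4). The total contribution is
$$
\lesssim t^{-4/3}\Big(1+\sum_{1\le|\beta|\le|\alpha|}\mathfrak G_\beta\Big).\tag{7.3}
$$

*Collisions in $O$.* Here $w=p$. With $A=A[G]$, integration by parts in $W$ gives
$$
2\int\frac{h_\alpha}pA:\nabla^2h_\alpha\le-2\int\frac{A\nabla h_\alpha\cdot\nabla h_\alpha}p+Ct^{-3}\int\langle W\rangle^2\frac{h_\alpha^2}p .
$$
The only other terms with more than $|\alpha|$ derivatives on $g$ are $2A\xi\cdot\nabla_W h_\alpha$ and $\partial A:\nabla_W^2h_{\alpha'}$, where $|\alpha'|=|\alpha|-1$. By Cauchy–Schwarz and (T1), their squares are
$$
\lesssim t^{-3}\sum_{|\beta|=|\alpha|}A\nabla_W h_\beta\cdot\nabla_W h_\beta .
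$$
After summing over multi-indices of the same order, the diffusion absorbs them, up to an error of the form (7.3).

In every remaining product, one factor has at most $501$ derivatives. The outer coefficient bounds of §5.1 and (5.9) show that these products also satisfy (7.3).

*Collisions in $I$.* In (7.1), one of $\beta,\beta'$ has order at most $500$. By (6.5) and Lemma 7.1,
$$
(\log t)^N\sum\nolimits'\|h_\beta\|_{L^2_5}^2n_{\beta'}\lesssim(\log t)^N(1+\sigma)\sum\nolimits'n_\beta n_{\beta'}\lesssim t^{2\kappa}\sum_{|\beta|<|\alpha|}n_\beta .
$$
By (6.6), the error in (7.1) is therefore at most
$$
Ct^{2\kappa}\nu\sum_{1\le|\beta|<|\alpha|}d_\beta+Ct^{2\kappa}\frac\nu{1+\sigma}\Big(1+\sum_{|\beta|\le N-1}|U_\beta|^2\Big).
$$
Multiply by $t^{-3\kappa|\alpha|}$. The first sum is $O(t^{-\kappa})$ times the weighted dissipation of lower order, and is absorbed. For the second, use (5.8) and $\nu/(1+\sigma)\lesssim(1+t-t_0)^{-1}$.

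Now sum over $\alpha$. The time derivative of $t^{-3\kappa|\alpha|}$ has the good sign, and (7.2) absorbs the $\mathfrak G_\beta$ in (7.3). We obtain
$$
\mathfrak E'\lesssim t^{-9/8}(\log t)(1+\mathfrak E)+(1+t-t_0)^{-1-\kappa}.
$$
Since $\mathfrak E(t_0)\lesssim1$, we have $\mathfrak E\lesssim1$, uniformly in $X_0$ and $t_0$.

Finally, $e^{\lambda|W|^2}\le1/p\lesssim t/\mathfrak w$. For $\alpha\ne0$, the square of the norm in (B2) is thus $O(t^{1+3\kappa N})=O(t^{1.003})$. The case $\alpha=0$ follows from Lemma 5.2. ∎

**Proof of Theorem 3.** For large $t_0$, Lemmas 5.4 and 7.2 improve (B1) and (B2). By continuity, both hold throughout the lifespan after $t_0$. Estimates (5.2)–(5.4) then bound $\{f\}_2$ on bounded time intervals. So the solution is global, by Proposition 3.1(a). Estimates (4.5)–(4.7) were proved in Section 5. ∎

## 8. Proofs of Theorems 1 and 2

**Reaching the late-time regime.** In Theorem 1, take $m=\varepsilon$. Since $\Phi(t_0)=0$, the free solution corresponds at time $t_0$ to
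$$
g=e^{-|W|^2}\,u_0(-W,X+W/t_0)\,\frac{m\omega(X+W/t_0)}{\Omega}.
$$
Use (4.3) in case (G), and $\nabla\ell\in C_b^\infty$ in case (S). Together with Proposition 3.1(b), they show that
$$
\max_{|\alpha|\le N}\sup e^{|W|^2/4}\Big|\partial^\alpha\Big(g(t_0)-e^{-|W|^2}u_0(-W,X)\Big)\Big|\tag{8.1}
$$
is as small as we wish, if we first take $t_0$ large and then $\varepsilon$ small.

In Theorem 2, Proposition 3.1(c) gives the same conclusion with $u_0$ replaced by $1$, taking $t_0$ large and then $\delta$ small.

In both cases, (4.4) holds with a constant independent of $t_0$. Theorem 3 gives global existence. By (4.5) and (5.3),
$$
G\lesssim\tilde\nu\,e^{-\Lambda|W|^2/2}.\tag{8.2}
$$
This and Proposition 3.1(b) give the bounds on $f$, $\rho$ and $E$ in Theorem 1.

**Thermalization.** By (4.5), the Maxwellians $M(t,X,\cdot)$ converge at the rate $t^{-0.99}$, uniformly in $X$, to a continuous nondegenerate family $M_\infty(X,\cdot)$. In $I$ we have $G=\nu g$. By (8.2), the region $O$ contributes only $O(mt^{-4})$. Hence
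$$
\Big\|\varrho-\nu\int M_\infty\,dW\Big\|_{L^1\cap L^\infty}\lesssim mt^{-0.99}.
$$
It follows that $\mathcal E=\mathcal E_\infty+O(mt^{-0.99})$, and therefore
$$
\Phi=\mu\mathcal E_\infty\log t+\Phi_\infty+O(mt^{-0.99}),\qquad|\Phi_\infty|\lesssim m\log t_0 .
$$
Set $M_X(\cdot)=M_\infty(X,\cdot-\Phi_\infty(X))$. For $t\ge2t_0$ we have $\sigma\ge t\nu/2$. The proof of (4.6) bounds $H^{1/2}$, so it also bounds $\|R\|_{L^1_W}$. Multiplying by $\nu$ and integrating in $X$ proves (1.2). For $1\le t\le2t_0$, (1.2) holds because both functions have mass $O(m)$.

The family $M_X$ is determined by $f$, so it does not depend on the choice of $t_0$. By (4.5), its moments differ from those of $g(t_0)$ by $O(t_0^{-0.99})$, up to the translation by $\Phi_\infty$. In Theorem 1, let $\varepsilon\to0$ and then $t_0\to\infty$ in (8.1). This identifies the limiting parameters and completes the proof of Theorem 1.

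**Stability in Theorem 2.** Here $\Phi=0$, so $f$ and $\mathcal M_m$ have the same coordinates and the same factor $\Omega$. Let $\eta_1\le1$ bound (8.1), with $u_0$ replaced by $1$, for both solutions. By (4.5) and (4.7), each of the two normalized solutions satisfies
$$
\sup_{t\ge t_0}\sup_X\big\|g(t,X,\cdot)-e^{-|W|^2}\big\|_{L^2_W}\lesssim(\eta_1+t_0^{-0.99})^{1/4}.
$$
The $H^{10}_W$ and Gaussian bounds in (4.5), together with (5.3), turn this into smallness of $f-\mathcal M_m$ in $L^1\cap L^\infty$, uniformly for $t\ge t_0$. Proposition 3.1(c) covers $[0,t_0]$. Taking $t_0$ large and then $\delta$ small makes the distance at most $\eta$ for all time. ∎
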